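\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,latexsym,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\proof}[1][]{{\it Proof#1: }}
\newcommand{\qed}{\hspace*{\fill} $\Box$ \vspace{3mm}}
\newcommand{\s}{\sigma}
\newcommand{\br}{\operatorname{Br}}
\newcommand{\pbr}{\operatorname{PBr}}

\begin{document}

\title{Powers of band generators: right-angled presentations and Hurwitz stabilisers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
L\"onne proved that powers of band generators with exponents at least $3$ generate a right-angled Artin subgroup of the braid group. We admit the exponent $2$ as well and determine exactly when his presentation remains valid. There are six conditions, each on at most four strands.

We also prove Kluitmann's conjecture that every subgroup generated by proper powers of band generators is the Hurwitz stabiliser of the corresponding Coxeter system. Hence all dual Artin groups are canonically isomorphic to the standard ones. An example shows that these subgroups need not be finitely presentable.
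\end{abstract}

\section{Introduction}

Regard the braid group $\br_n$ as the mapping class group of a disc punctured at the vertices $1,\dots,n$ of a convex polygon. The half twist on the chord $[ij]$, $i<j$, is the \emph{band generator}
$$
a_{ij}=\s_{j-1}\cdots\s_{i+1}\,\s_i\,\s_{i+1}^{-1}\cdots\s_{j-1}^{-1}.
$$
Throughout, $M=(m_{ij})$ is a symmetric matrix of exponents which is \emph{non-redundant}, that is $m_{ij}\in\{0,2,3,\dots\}$ for $i\ne j$. A chord $e=[ij]$ with $m_{ij}\neq0$ is called an \emph{edge}, and we put $b_e=b_{ij}=a_{ij}^{m_{ij}}$. We study the subgroup
$$
E_M=\langle\, b_e,\ e\text{ an edge}\,\rangle\subset\br_n
$$
introduced by Kluitmann \cite{klui}. It is a quotient of the right-angled Artin group
$$
G_M=\langle\, b_e\mid b_eb_{e'}=b_{e'}b_e\text{ if $e,e'$ are disjoint}\,\rangle,
$$
where chords are disjoint if they neither cross nor share a vertex.

The map $G_M\to E_M$ is an isomorphism if all edges have the form $[i,i+1]$, by Crisp and Paris \cite{cp}, and if no exponent equals $2$, by L\"onne \cite[Thm.~1.1]{loe}. Koberda \cite{kob} has a similar result for sufficiently high powers of general mapping classes. Our first theorem gives the exact range of validity.

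A \emph{$2$-edge} is an edge of exponent $2$. A \emph{triangle} consists of three vertices joined pairwise by edges. It is a \emph{$2$-triangle} if exactly one side, its \emph{base}, is a $2$-edge. The other sides are then its \emph{legs}, and they meet in the \emph{apex}. A $2$-triangle is \emph{tight} if it has a leg of exponent $3$.

\begin{thm}
\label{raag}
The natural map $G_M\to E_M$ is an isomorphism if and only if the following conditions hold.
\begin{enumerate}
\item[(1)] The exponents $m,m',m''$ of any triangle satisfy $\frac1m+\frac1{m'}+\frac1{m''}\le1$.
\item[(2)] If $[au]$ is a $2$-edge, no edge at $a$ crosses an edge at $u$.
\item[(3)] If $[au],[bv]$ are disjoint $2$-edges, then $[ab],[uv]$ are not both edges.
\item[(4)] No edge at the apex of a tight triangle crosses its base.
\item[(5)] A leg of a tight triangle is a leg of no other $2$-triangle.
\item[(6)] No edge of exponent $4$ is a leg of two $2$-triangles with different apexes.
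\end{enumerate}
\end{thm}

Without $2$-edges all six conditions hold, which is L\"onne's theorem. At the other extreme, for a set of standard generators $a_{ij}^2$ of the pure braid group, they say that the edges form no cycle of length $3$ or $4$ and no self-crossing path of length $3$.

Our second theorem identifies $E_M$ whether or not these conditions hold. Let $C_M=\langle s_1,\dots,s_n\rangle$ and $A_M$ be the Coxeter and the Artin group of $M$, with $0$ read as $\infty$. The braid group acts on $n$-tuples in any group by the Hurwitz moves
$$
(\dots,x,y,\dots)\s_i=(\dots,y,y^{-1}xy,\dots),
$$
where $x$ is the $i$-th entry.

\begin{thm}
\label{stab}
The stabiliser of $(s_1,\dots,s_n)\in C_M^n$ is $E_M$.
\end{thm}

Kluitmann conjectured this and proved it when no exponent is $2$, and D\"orner \cite{doe} settled the types $A,D,E$; see \cite[Sec.~1]{loe}. Our proof refines the argument for Hurwitz transitivity in \cite{bdsw}. It uses a recent theorem of Wegener \cite{weg}, which is not needed for theorem \ref{raag}.

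\begin{cor}
\label{dual}
For every Coxeter system of finite rank and every Coxeter element, the canonical map from the Artin group to the dual Artin group is an isomorphism.
\end{cor}

This was known in finite type \cite{bes,bw}, in affine type \cite{ms}, in rank three \cite{dps}, for certain combinations of these cases by work of Resteghini (see \cite{ob}), and, by O'Brien \cite{ob}, if all labels are at least $4$.

The next two sections contain the proofs of the two theorems. In the last one we show that $E_M$ has no finite presentation in general.

\section{Right-angled presentations}

Like L\"onne we let braids act on the universal Coxeter group. Its elements are words without equal adjacent letters, and we write $i$ for the $i$-th generator. He follows long alternating subwords. Squares of band generators may destroy these, so we follow a larger family of subwords.

We may add vertices which lie on no edge, since the braid group of a subpolygon maps to that of the polygon preserving band generators. We add such a vertex $0$ before all others and use only words which begin and end with $0$.

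\paragraph*{Definition}
Let $y=[pq]$ be an edge. The letters other than $p,q$ cut a word into \emph{blocks}, which are possibly empty words in $p,q$. A block is \emph{essential} if it has odd length and its two neighbours lie on the same side of $y$, or if it has even length and $y$ separates them.

\medskip
This is a variant of the critical subwords of \cite{loe}.

\begin{lemma}
\label{act}
Let $y=[pq]$ have exponent $m$, and apply $b_y^N$, $N\ne0$, to a word.
\begin{enumerate}
\item[a)] Letters outside $y$ and inessential blocks are retained. An essential block is multiplied on the left by $(pq)^{\pm mN}$, where the sign depends only on the side of its left neighbour.
\item[b)] If the right (left) neighbour of a letter $x\notin y$ belongs to $y$, then its new right (left) neighbour belongs to $y$ or is separated from $x$ by $y$.
\end{enumerate}
\end{lemma}

\proof
Let $p<q$ and $d=(pq)^{mN}$. Then $b_y^N$ maps $p$ to $dp$ and $q$ to $dq$, maps $i$ to $d\,i\,d^{-1}$ for $p<i<q$, and fixes the other letters \cite[proof of Prop.~2.1]{loe}. Collecting these factors gives the rule for blocks. A non-empty block can vanish only if it is essential of even length. Its neighbours are then separated by $y$. So there is no further cancellation, and b) follows too.
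\qed

Assume now (1)--(6). By (1) a tight triangle has a \emph{short leg} of exponent $3$ and a \emph{long leg} of exponent at least $6$. By (5) either leg determines the triangle.

\paragraph*{Definition}
A \emph{spiral} of an edge $[pq]$ is an alternating word in $p,q$ of length at least $4$, subject to two requirements. If $[pq]$ is a leg with apex $q$, it contains $qpqpq$. If $[pq]$ is a long leg with apex $q$, it contains $qpqpqpq$.

\begin{lemma}
\label{blocks}
In lemma \ref{act} the following essential blocks turn into spirals:
\begin{enumerate}
\item[a)] the empty block;
\item[b)] the block $p$, unless $y$ is a $2$-edge and it turns into $qpq$, or $y$ is a short leg with apex $p$ and it turns into $qpqpq$;
\item[c)] the block $pqp$, if $y$ is a leg with apex $q$, unless $y$ is a short leg and it turns into $qpq$;
\item[d)] the blocks $qpq$ and $pqpqp$, if $y$ is a long leg with apex $q$.
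\end{enumerate}
\end{lemma}

\proof
A block of length $\lambda$ acquires length $2m|N|\pm\lambda$. If $\lambda$ is odd and the new length is $2m-\lambda$, the end letter changes. The claims follow by comparing with the definition. For $m=3$ and $m=4$ we use that a leg has only one apex, by (5) and (6).
\qed

We call the two exceptional outcomes in b) \emph{heads}. Conditions (1) and (5) imply:
\begin{itemize}
\item[$(*)$] If $[pq]$ is a $2$-edge or a short leg with apex $p$, and $[px]$ is a $2$-edge, then $p,q,x$ do not form a triangle.
\end{itemize}

\paragraph*{Definition}
A \emph{chain} is a sequence of distinct letters
$$
K=(a,u_1,\dots,u_r\mid v_t,\dots,v_1,b),\qquad r\ge1,\ t\ge0,
$$
such that $[ab]$, $[au_i]$, $[bv_j]$ are edges and no $[au_i]$ crosses any $[bv_j]$. Each $[au_i]$ has to be a $2$-edge, with two possible exceptions:
\begin{itemize}
\item $[au_1]$ may be a short leg with apex $a$. Then the end $a$ is \emph{thick}.
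\item $[au_r]$ may be the short leg of a tight triangle with base $[ab]$. Then $u_r$ is \emph{exceptional}.
\end{itemize}
The same is required of the $[bv_j]$, and at most one letter may be exceptional.

\medskip
Put $Q=u_1a\,u_1\cdots u_r$, or $Q=u_1a\,u_1a\,u_1\cdots u_r$ if $a$ is thick. For $t\geq1$ define $R$ in the same way from $b,v_1,\dots,v_t$. A star denotes the reversed word.

\paragraph*{Definition}
The \emph{traces} of $K$ are the following words and their reverses.
\begin{enumerate}
\item[i)] If $t\ge1$: the word $QR^*$.
\item[ii)] If $t=0$ and $a,b,u_r$ do not form a $2$-triangle: the words $Qbz$, where $z$ is a letter such that $[bz]$ meets the convex hull of $a,u_1,\dots,u_r$.
\item[iii)] If $t=0$ and $a,b,u_r$ form a $2$-triangle: the word $QbQ^*$. If $r=1$ and $[u_1b]$ is a short leg, we take $QbQbQ$ instead. If $[u_rb]$ is a long leg with apex $b$, we also admit $Qbu_rbQ^*$.
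\end{enumerate}
Their \emph{owners} are $[au_1]$ and, if $t\ge1$, $[bv_1]$. A spiral of an edge also counts as a trace, owned by that edge.

\begin{prop}
\label{trace}
Suppose that $w$ contains a trace, that the edge $y$ is not one of its owners, and that $N\neq0$. Then $(w)b_y^N$ contains a trace each of whose owners is either $y$ or a former owner disjoint from $y$.
\end{prop}

\proof
We are done if some block turns into a spiral, so assume that none does. By lemma \ref{blocks}, essential blocks of length one then turn into heads, and $y$ separates no two adjacent letters. Hence any stretch of the trace without letters of $y$ lies on one side of $y$ and survives. In particular a spiral survives if it has no letter in $y$. For $t\ge1$ the two ends of a chain play symmetric roles.

The following step, which we call a \emph{cut}, occurs several times. Let $y=[ax]$ and let the trace contain $u_1a\,u_1\cdots u_i\,x$, where $i\geq1$, $x\notin\{u_1,\dots,u_i\}$, and $[au_1],\dots,[au_i]$ are $2$-edges. Then $a$ turns into a head. By lemma \ref{act}\,b) and $(*)$ we obtain a trace of type ii) of the chain $(a,x,u_1,\dots,u_{i-1}\mid u_i)$, owned by $y$.

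\medskip\noindent
\emph{Case 1: $y=[pq]$ shares a vertex with the owner $e=[px]$ of a spiral or of a thick end.}
Up to reversal the trace contains $xpxp$. The first $p$ turns into a head $Q$. By lemma \ref{act}\,b) we get a trace $Qxz$ of $(p,q\mid x)$, unless $p,q,x$ form a $2$-triangle.

In that event either $y$ is the base, or $y$ is the short leg and $e$ the long leg. In both situations a spiral of $e$ contains $xpxpx$, and it contains $xpxpxpx$ if $[qx]$ is a short leg. This yields the required trace $QxQ$ or $QxQxQ$. For a thick end $e$ is a short leg, so $y$ must be the base. This is the next case.

\medskip\noindent
\emph{Case 2: the end $a$ is thick, $y=[kj]$ is the base of its tight triangle with $k=u_1$, and case 1 does not settle the claim at the other end.}
The trace begins with $kakakx$, where $x$ follows $k$ in the chain.

Suppose first that $r\ge2$ or $b\ne j$. We claim that $x\neq j$ and that $x$ lies on the same side of $y$ as $a$. If $r\ge2$, then $[ax]$ is an edge of exponent at most $3$, so $x\ne j$ and (4) applies. If $r=1$, then $b$ lies on the side of $a$ by (4), and it suffices to exclude $j=v_i$. If $[bj]$ were a $2$-edge or $j$ exceptional, then $a,b,j$ would be a second $2$-triangle on the leg $[aj]$, contrary to (5). If $b$ were thick and $j=v_1$, then by assumption $y$ would be the base of its triangle as well. Two of the four legs over $y$ would then cross, contrary to (2). This proves the claim. So the second and third $k$ both turn into $jkj$, and we obtain the trace $jkj\,a\,jkj$ of $(k,j\mid a)$.

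Now let $r=1$ and $b=j$. If $t\geq1$, then $b$ is not thick, since otherwise case 1 would apply there. No letter is exceptional, since $[ab]$ is a leg. So we can cut at the end $b$. If $t=0$, the trace is $kakak\,j\,kakak$. The factor $(jk)^2$ which turns $k$ into $jkj$ turns $kjk$ into $j$. We obtain $jkj\,aja\,jkj$, the additional trace of $(k,j\mid a)$ admitted in iii).

\medskip
From now on the trace belongs to a chain $K$, and $y$ shares no vertex with the owner of a thick end.

\medskip\noindent
\emph{Case 3: $y$ has no vertex in $K$.}
The trace survives, except possibly for the letter $z$ in type ii) if $z\in y$. By lemma \ref{act}\,b) its substitute lies in the same gap between cyclically consecutive vertices of $K$, so it is again admissible.

\medskip\noindent
\emph{Case 4: $y=[pq]$ with $p\in K$, $q\notin K$.}

If $p=a$, the letter $a$ in each copy of $Q$ or $Q^*$ turns into the same head. We get a trace of $(a,q,u_1,\dots,u_r\mid v_t,\dots,v_1,b)$, using lemma \ref{act}\,b) for $z$.

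Let $p=b$ and $t=0$. In type ii) we have $q\ne z$, since otherwise $y$ would separate two of $a,u_1,\dots,u_r$. So in types ii) and iii) the letter $b$ after $Q$ is a block. If it is inessential, the trace is of type ii) and survives. Otherwise we get the trace of $(a,u_1,\dots,u_r\mid q,b)$.

Let $p=u_i$. Then $y$ does not cross $[ab]$, by (2), or by (4) if $u_i$ is exceptional. So all other letters of $K$ lie on one side of $y$, and the letter $u_i$ between $a$ and $b$ turns into a head. We get a trace of $(u_i,q\mid u_{i-1},\dots,u_1,a)$. For $i=1$ it is of type ii): lemma \ref{act}\,b) provides $z$, and $u_1,q,a$ form no $2$-triangle by $(*)$, or by (5) if $u_1$ is exceptional.

The remaining choices of $p$ are symmetric to these.

\medskip\noindent
\emph{Case 5: both vertices of $y$ are in $K$.}
The possibilities $[u_iu_{i'}]$, $[v_jv_{j'}]$, $[u_iv_j]$ are excluded by (1) and (3), or by (5) if one of the two letters is exceptional. Up to symmetry the following remain.

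If $y=[au_i]$, then $i\geq2$ as $y$ is not an owner, and we cut. If $y=[av_t]$, then $u_r$ is not exceptional by (1), and we cut. If $y=[ab]$ and the trace is of type ii), we cut as well.

If $y=[ab]$ in type i) or iii), then $a$ and $b$ are essential blocks with neighbours on the same side. The factor $(ba)^m$ which turns $a$ into a head turns $b$ into a spiral of length $2m+1$, contrary to our assumption.

If $y=[u_ib]$ with $i<r$, then $y$ is a leg with apex $b$. The block $u_i$ is essential by (2) and turns into a spiral, which is again excluded.

Finally let $y=[u_rb]$ and $t=0$. The trace is of type iii), and the block following $Q$'s letters $a,u_1,\dots,u_{r-1}$ is $u_rbu_r$ or $u_rbu_rbu_r$, with equal neighbours. By lemma \ref{blocks}\,c),d), $y$ is a short leg with apex $b$, and $u_rbu_r$ turns into $bu_rb$. We get a trace of $(u_r,b\mid u_{r-1},\dots,u_1,a)$, in which $b$ is exceptional. For $r=1$ this trace is $bu_1b\,a\,bu_1b$, and it arises from $QbQbQ$.
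\qed

\begin{prop}
If (1)--(6) hold, then $G_M$ injects into $\br_n$.
\end{prop}

\proof
Write $1\ne g=b_{y_1}^{N_1}\cdots b_{y_L}^{N_L}\in G_M$ with $L$ minimal. Add a vertex $x$ separated from $0$ by $y_1$, and let $w=0x0$. The first factor creates a spiral of $y_1$. Suppose that after $\nu$ factors there is a trace each of whose owners is some $y_\mu$, $\mu\le\nu$, disjoint from $y_{\mu+1},\dots,y_\nu$. By minimality $y_{\nu+1}$ is not an owner, so proposition \ref{trace} gives the same assertion for $\nu+1$. Hence $(w)g$ contains a trace, whereas $w$ contains no vertex of an edge.
\qed

\begin{prop}
If one of (1)--(6) fails, then $G_M\to E_M$ is not injective.
\end{prop}

\proof
Consider the first condition which fails. If it is (1), then three generators which are free in $G_M$ generate a subgroup of finite index in $\br_3$, by proposition \ref{three} below. That subgroup contains $\mathbb Z^2$.

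In the other cases we find disjoint arcs which are images of edges $e\ne e'$ under $E_M$. Then conjugates of $b_e$ and $b_{e'}$ commute in $E_M$. If $e$ and $e'$ meet, this is impossible in $G_M$, which retracts onto the free group on $b_e,b_{e'}$.

Let $D(j,l;k)$ be the arc from $j$ to $l$ which follows $[jk]\cup[kl]$ just outside the convex hull of $j,k,l$. A half twist on $[kl]$ shifts the sequence
$$
D(j,l;k),\quad [jk],\quad [jl],\quad D(j,k;l)
$$
by one step. So $D(j,l;k)$ is the image of $[jl]$ under $b_{kl}^{\pm1}$ if $m_{kl}=2$, and under $b_{jk}^{\pm1}$ if $m_{jk}=2$. It also follows that in a tight triangle with base $[jk]$ and apex $l$, the arc $D(j,k;l)$ is an image of the long leg.

The arc $D(j,l;k)$ is disjoint from every chord at $k$ which crosses $[jl]$. This settles (2) and (4).

In the remaining cases we name four vertices $1,2,3,4$ in cyclic order, in either orientation. Note that $D(2,3;1)$ and $D(4,1;3)$ are disjoint.

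If (3) fails, then by (2) we may assume that $m_{12}=m_{34}=2$ and that $[23],[14]$ are edges. So $b_{12}^{\pm1}b_{23}b_{12}^{\mp1}$ commutes with a conjugate of $b_{14}$ by a power of $b_{34}$. This fails in the retract $\langle b_{12}\rangle*\langle b_{23},b_{14}\rangle$ of $G_M$.

Suppose (5) fails for two triangles with the same apex. By (2) they lie on opposite sides of the common leg. So we may assume that the apex is $1$, the bases are $[23],[34]$, and $1,2,3$ is tight. The two disjoint arcs are then images of distinct edges at $1$.

Finally suppose two $2$-triangles with different apexes share a leg. By (1) and (3) their bases cross, so by (4) neither is tight. Thus only the failure of (6) remains, with $m_{13}=m_{24}=2$, $m_{23}=4$ and edges $[12],[34]$. For a suitable sign $\epsilon$, the braid $a_{23}^{2\epsilon}$ takes $[12]$ to $D(1,2;3)$. By mirror symmetry $a_{23}^{-2\epsilon}$ takes $[34]$ to $D(3,4;2)$. Hence $D(1,2;3)$ is disjoint from the image of $D(3,4;2)$ under $b_{23}^\epsilon$. So $b_{13}^{\pm1}b_{12}b_{13}^{\mp1}$ commutes with a conjugate of $b_{34}$ by a word in $b_{23},b_{24}$. This fails in the retract $\langle b_{13}\rangle*\langle b_{12},b_{34}\rangle$.
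\qed

The last two propositions prove theorem \ref{raag}.

\section{The Hurwitz stabiliser}

Put $f=(s_1,\dots,s_n)$ and $c=s_1\cdots s_n$, and let $S$ be the stabiliser of $f$. The braid $\s_{j-1}\cdots\s_{i+1}$ brings the $j$-th entry of a tuple unchanged next to the $i$-th. Moreover $\s^m$ fixes a pair exactly if it satisfies the braid relation of length $m$. So $E_M$ fixes the tuple of generators of $A_M$, and in particular $E_M\subset S$.

We use the geometric representation of $C_M$, with simple roots $\alpha_i$ and invariant form $B(\alpha_i,\alpha_i)=2$, $B(\alpha_i,\alpha_j)=-2\cos(\pi/m_{ij})$, which is $-2$ for $m_{ij}=0$. We begin with three strands. The growth argument below is of the kind used for mutations of rank three quivers, cf.\ \cite{ft}.

\begin{prop}
\label{three}
Theorem \ref{stab} holds for $n=3$.
\end{prop}

\proof
Conjugation by $\delta=\s_2\s_1$ permutes the band generators cyclically, and $f\delta$ is conjugate to $(s_3,s_1,s_2)$. The automorphism $\s_i\mapsto\s_{3-i}^{-1}$ corresponds to reversing tuples of involutions. So we may permute the three exponents at will.

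If $C_M$ is reducible, say $m_{13}=m_{23}=2$, then any $g\in S$ preserves the third strand. Forgetting that strand gives a power of $\s_1^{m_{12}}$, and the kernel of the forgetful map is generated by $b_{13},b_{23}$. So assume that at most one exponent is $2$.

The group $\br_3/\langle\delta^3\rangle=\operatorname{PSL}_2(\mathbb Z)$ acts on the Farey tessellation by
$$
a_{12}\mapsto\begin{pmatrix}1&0\\-1&1\end{pmatrix},\quad
a_{13}\mapsto\begin{pmatrix}0&1\\-1&2\end{pmatrix},\quad
a_{23}\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix}.
$$
These fix the vertices $0,1,\infty$ of a tile $T$, whose stabiliser is $\langle\delta\rangle$. Let $\beta_1,\beta_2,\beta_3$ be roots of the entries of $fg$. We give the fixed vertex of $ga_{ij}g^{-1}$ the \emph{weight} $|B(\beta_i,\beta_j)|$ and put
$$
P(gT)=B(\beta_1,\beta_2)B(\beta_1,\beta_3)B(\beta_2,\beta_3).
$$
Both are well defined, as the stabiliser of $0$ is $\langle\s_1,\delta^3\rangle$, and both are $S$-invariant. We have $P(T)\le0$. The move $\s_1$ replaces the roots by $\beta_2,\beta_1-B(\beta_1,\beta_2)\beta_2,\beta_3$. Hence two tiles whose common side has weights $x,y$ satisfy
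$$
P+P'=x^2y^2.\eqno(**)
$$

Call a vertex \emph{special} if it is in the $E_M$-orbit of a vertex of $T$. Special vertices have weight at most $2$. We claim:
\begin{enumerate}
\item[a)] A tile with a special vertex has $P>0$, unless it is an $E_M$-translate of $T$ or has a special vertex of weight $0$.
\item[b)] A non-special neighbour of a special vertex has weight at least $2$.
\end{enumerate}
By symmetry it suffices to consider the vertex $\infty$. Let $x,y,z$ be the weights of $\infty,0,1$. We may assume $y\le z$, so $z\ge1$. Put $m=m_{23}$ and $q_k=\sin(k\pi/m)/\sin(\pi/m)$, or $q_k=k$ if $m=0$. The second entry of $f\s_2^k$ has the root $q_{k-1}\alpha_2+q_k\alpha_3$. So the vertex $k\in\mathbb Z$ has weight $|y_k|$ and the tile $(\infty,k,k+1)$ has $P=xy_ky_{k+1}$, where
$$
y_k=q_{k-1}y+q_kz.
$$
This gives a).

For b) let $k$ be non-special, so $k\not\equiv0,1$ modulo $m$. If $y\geq1$, then $|y_k|\ge y+z\ge2$. If $y=0$, then $b_{12}$ maps $1$ to $-1$, so also $k\not\equiv-1$. Hence $|q_k|\ge x\ge\sqrt2$, which suffices if $z\ge\sqrt2$. If $z=1$, then
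$$
b_{12}b_{13}\mapsto\begin{pmatrix}-2&3\\1&-2\end{pmatrix}
$$
maps $2$ to $\infty$ and $\infty$ to $-2$. So also $k\not\equiv\pm2$, whence $m=0$ or $m\ge6$, and $|q_k|\ge x^2-1\ge2$.

Next we show that tiles without special vertex have $P>0$. Suppose we leave a tile through a side with weights $x,y\ge2$, the third weight being at most $\max(x,y)$. By $(**)$ the next tile has $P>0$, and its new vertex has weight at least $xy-\max(x,y)\ge\max(x,y)$. So the hypothesis holds again for its two other sides. On the path from $T$ to a tile without special vertex, b) provides the hypothesis when we leave the last tile with a special vertex.

Now let $g\in S$. Then $P(gT)\le0$. After multiplying $g$ by an element of $E_M$ we may therefore assume $g=a^\epsilon\delta^k$, where $\epsilon=0$, or $\epsilon=1$ and $a$ is the band generator of exponent $2$. If an exponent $2$ occurs, then $3\mid k$, since $g$ preserves weights. The central braid $\delta^3$ acts on $f$ as conjugation by $c$.

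If $C_M$ is infinite, its centre is trivial and $c$ has infinite order \cite{how}. From $g^6\in S$ we get $\delta^{6k}\in S$, so $k=0$. As $a\notin S$, we conclude $g=1$.

If $C_M$ is finite, we may take $(m_{12},m_{13},m_{23})=(2,3,m)$ with $m=3,4,5$. The least central power of $c$ is $c^d$ with $d=4,3,5$ respectively. The braid
$$
h=b_{23}b_{12}b_{13}\mapsto\begin{pmatrix}m-2&3-2m\\1&-2\end{pmatrix}
$$
has order $3,2,3$ modulo the centre and exponent sum $m+5$. Hence $\delta^{3d}\in E_M$, which settles the case $\epsilon=0$. For $m=4,5$ the case $\epsilon=1$ cannot occur, since $a_{12}$ maps $1$ to $\infty$ and their weights differ. For $m=3$ we have $b_{13}hT=(0,\frac12,1)=a_{12}^{-1}T$, so we can arrange $\epsilon=0$.
\qed

For general $n$ we recall some facts from \cite{dy1,dy2}. Let $\ell$ be the length on $C_M$. For a positive root $\beta$ with reflection $s_\beta$ we have $\ell(xs_\beta)<\ell(x)$ if and only if $x\beta<0$. A subgroup $W'$ generated by reflections is a Coxeter group on its \emph{canonical generators}, whose positive roots serve as simple roots for the positive roots of $W'$. Each coset $xW'$ contains an element $z$ which keeps all these roots positive. So $v\mapsto zv$ preserves whether multiplication by a reflection of $W'$ raises or lowers the length. Recall also that $c$ is not a product of fewer than $n$ reflections \cite{bdsw}.

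\begin{thm}[Wegener {\cite[Main Theorem]{weg}}]
\label{wegener}
Let $c=t_1\cdots t_n$ with reflections $t_i$, and let $w=t_1\cdots t_k$. All factorisations of $w$ into $k$ reflections are Hurwitz equivalent, and one of them consists of the canonical generators of $\langle t_1,\dots,t_k\rangle$.
\end{thm}

This applies to any consecutive factors, since Hurwitz moves bring them to the front unchanged.

\paragraph*{Definition}
The \emph{path} of $g\in\br_n$ is the sequence $x_i=t_1\cdots t_i$, $0\le i\le n$, where $fg=(t_1,\dots,t_n)$. It has a \emph{peak} at $i$ if $\ell(x_{i-1})<\ell(x_i)>\ell(x_{i+1})$.

\medskip
Multiplying $g$ on the right by $\s_i$ changes only $x_i$.

\begin{lemma}
\label{valley}
Let $x=x_j$, $y=x_{j+k}$, $W'=\langle t_{j+1},\dots,t_{j+k}\rangle$, and let $z\in xW'$ be as above. Then $(t_{j+1},\dots,t_{j+k})$ is Hurwitz equivalent to a tuple $(r_1,\dots,r_k)$ of the canonical generators of $W'$ such that for some $0\le p\le k$
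$$
x=z\,r_p\cdots r_1,\qquad y=z\,r_{p+1}\cdots r_k.
$$
In particular the corresponding path has no peak between $x$ and $y$.
\end{lemma}

\proof
We use the Euler form, cf.\ \cite{hk}. It is the bilinear form $\chi$ with $\chi(\xi,\eta)+\chi(\eta,\xi)=B(\xi,\eta)$ and $\chi(\alpha_i,\alpha_l)=0$ for $i>l$. Roots $\beta_i$ of the entries of any $fg$ also satisfy $\chi(\beta_i,\beta_l)=0$ for $i>l$, since each move $\s^{\pm1}$ preserves this property.

Put $w=x^{-1}y$. We claim that a positive root $\beta$ of $W'$ with $x\beta<0$ satisfies $w^{-1}\beta<0$. By theorem \ref{wegener}, $(t_1,\dots,t_{j+k})$ is Hurwitz equivalent to a tuple of canonical generators $\rho_l$ of the group it generates. Let $\gamma_l$ be their positive roots. If $w^{-1}\beta>0$, then $y$ makes this root negative, so $-x\beta=\rho_1\cdots\rho_{i-1}\gamma_i$ for some $i$. Triangularity and the identity $\chi(\gamma_l,\rho_l\xi)=-\chi(\xi,\gamma_l)$ show that $\chi(\gamma_l,\rho_1\cdots\rho_{i-1}\gamma_i)$ is $1$ for $l=i$ and $0$ otherwise. As $\beta$ is a non-negative combination of the $\gamma_l$, we get $\chi(\beta,x\beta)\le0$.

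On the other hand $x\beta-\beta$ lies in the span of $\beta_1,\dots,\beta_j$, and $\beta$ lies in the span of $\beta_{j+1},\dots,\beta_{j+k}$. Hence $\chi(\beta,x\beta)=\chi(\beta,\beta)=1$. This contradiction proves the claim.

So in $W'$ the inversion set of $z^{-1}x$ is contained in that of $w^{-1}$. Therefore some reduced word $r_1\cdots r_k$ for $w$ begins with a word for $x^{-1}z$. Theorem \ref{wegener} gives the remaining assertions.
\qed

\paragraph*{Definition}
A \emph{gallery} is a sequence of braids in which each arises from the previous one by right multiplication with a power of some $\s_i$. The \emph{height} of $g$ is the maximum of the numbers
$$
h_i=\ell(x_i)-\tfrac{n}{n+1}\,i,\qquad 0\le i\le n.
$$

Consecutive $h_i$ compare in the same way as the lengths $\ell(x_i)$. The fractional part of $h_i$ determines $i$. By lemma \ref{valley} with $k=2$, a peak at $i$ can be removed by a power of $\s_i$, and this lowers $h_i$.

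\begin{lemma}
\label{low}
Two braids of height less than $H$ in the same coset $g\langle\s_i,\s_{i+1}\rangle$ are joined by a gallery of braids of height less than $H$.
\end{lemma}

\proof
On the coset only $x_i$ and $x_{i+1}$ vary. Apply lemma \ref{valley} to $x=x_{i-1}$ and $y=x_{i+2}$. Any member of the coset without a peak at $i$ or $i+1$ has height less than $H$. By removing peaks we may assume that both braids are of this kind.

Such a path descends from $x$ to some $zv$ and then ascends to $y$. In the Bruhat order of $W'$, $v$ lies below both $r_p\cdots r_1$ and $r_{p+1}\cdots r_3$, so $v=1$. As there are three steps, the path deletes the letters of the first word one at a time and then inserts those of the second. Any two such paths are related by changing one term at a time among paths of this form. By theorem \ref{wegener} each change is effected by a power of $\s_i$ or $\s_{i+1}$. So we may assume that both braids give the triple $(r_1,r_2,r_3)$.

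By proposition \ref{three} they now differ by a product of elements fixing this triple, each of which is a power of $\s_i$, of $\s_{i+1}$, or of
$$
\s_{i+1}\s_i\s_{i+1}^{-1}=\s_i^{-1}\s_{i+1}\s_i.
$$
The first two kinds are single steps of a gallery. The third takes three steps, through $(r_1,r_3,r_3r_2r_3)$ or, at our choice, through $(r_1r_2r_1,r_1,r_3)$. The former has no peak if $p\le1$, and the latter has none if $p\ge2$.
\qed

\begin{prop}
\label{gallery}
Every $g\in S$ is joined to $1$ by a gallery of braids of height less than $1$.
\end{prop}

\proof
Heights are non-negative multiples of $\frac1{n+1}$. Choose a gallery $(g_\nu)$ from $1$ to $g$ whose maximal height $H$ is least, and suppose $H\ge1$. Call a braid \emph{low} if its height is less than $H$. Both ends are low. There is only one index $r$ for which $h_r=H$ can occur, and there the path has a peak. So we can choose low braids $g'_\nu\in g_\nu\langle\s_r\rangle$, with $g'_\nu=g_\nu$ if $g_\nu$ is low.

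Then $g'_\nu$ and $g'_{\nu+1}$ lie in one coset of some $\langle\s_r,\s_i\rangle$. If $i=r$, they are one step apart. If $|i-r|=1$, lemma \ref{low} joins them by a low gallery. Otherwise $g'_{\nu+1}=g'_\nu\s_r^k\s_i^l$, and $g'_\nu\s_r^k$ is low because each term of its path occurs in the path of $g'_\nu$ or $g'_{\nu+1}$. We obtain a low gallery from $1$ to $g$, a contradiction.
\qed

For $J\subset\{1,\dots,n\}$ let $c_J$ be the product of the $s_j$, $j\in J$, in increasing order. A braid of height less than $1$ has $\ell(x_i)=i$ for all $i$. Its path is thus a Bruhat chain below $c$, so $x_i=c_{\{\pi(1),\dots,\pi(i)\}}$ for a permutation $\pi$.

Let $g_\pi$ be the positive permutation braid which rearranges $1,\dots,n$ into $\pi(1),\dots,\pi(n)$. It has exactly this path. Indeed $c_J^{-1}c_{J\cup\{q\}}$ is the conjugate of $s_q$ by the product of the $s_j$ with $q<j\in J$. So if $\pi(i)=p<q=\pi(i+1)$, then $\s_i$ replaces the term $c_{J\cup\{p\}}$ by $c_{J\cup\{q\}}$.

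\begin{lemma}
\label{loops}
For all $\pi$ and $i$ we have $S\cap g_\pi\langle\s_i\rangle g_\pi^{-1}\subset E_M$.
\end{lemma}

\proof
The braid $g_\pi\s_1g_\pi^{-1}$ is the band generator on $[\pi(1)\pi(2)]$, which settles $i=1$. For $i\ge2$ we show by induction that $S\cap g_\pi\langle\s_{i-1},\s_i\rangle g_\pi^{-1}\subset E_M$. For this we may assume $\pi(i-1)<\pi(i)<\pi(i+1)$.

Modulo $\alpha_{\pi(1)},\dots,\alpha_{\pi(i-2)}$, the positive roots of the entries of $fg_\pi$ at these three places are $\alpha_{\pi(i-1)},\alpha_{\pi(i)},\alpha_{\pi(i+1)}$. So every positive root of the subgroup generated by these entries is a non-negative combination of their roots, and they are its canonical generators. By proposition \ref{three} their stabiliser is generated by powers of the three elements $u\s_{i-1}u^{-1}$ with $u=1,\s_i,\s_{i-1}\s_i$. Each $g_\pi u$ is a positive permutation braid, so the claim for $i-1$ applies.
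\qed

\proof[ of thm.\ \ref{stab}]
Let $g\in S$, take a gallery $(g_\nu)$ as in proposition \ref{gallery}, and let $\pi_\nu$ be the permutation of the path of $g_\nu$. We show $g_\nu\in E_Mg_{\pi_\nu}$ by induction. Let $g_{\nu+1}=g_\nu\s_i^k$. Then $\pi_\nu$ and $\pi_{\nu+1}$ differ at most at the places $i,i+1$, so $g_{\pi_{\nu+1}}\in g_{\pi_\nu}\langle\s_i\rangle$. The braid $g_{\pi_\nu}\s_i^kg_{\pi_{\nu+1}}^{-1}$ fixes $f$, hence lies in $E_M$ by lemma \ref{loops}. This completes the induction. The last permutation is the identity, so $g\in E_M$.
\qed

\proof[ of cor.\ \ref{dual}]
Number the generators so that the Coxeter element is $c$, and let $\tilde f$ be the tuple of generators of $A_M$. By \cite[Thm.~B]{ob} the canonical map is an isomorphism if and only if $A_M\to C_M$ is injective on the set of entries of the tuples $\tilde fg$. Any entry can be moved to the front unchanged. So suppose $fg$ and $fg'$ have the same first entry. By theorem \ref{wegener} there is $h\in\langle\s_2,\dots,\s_{n-1}\rangle$ with $fgh=fg'$. Then $ghg'^{-1}$ lies in $E_M$ and therefore fixes $\tilde f$. Hence $\tilde fg$ and $\tilde fg'$ have the same first entry.
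\qed

\section{Further prospects}

In view of \cite{loe} one would like a finite presentation of $E_M$ for every $M$. There is none in general. Zaremsky \cite{za} showed that the pure braid group $\pbr_4$ has coabelian subgroups which are finitely generated but not finitely presentable, and such a group occurs among the $E_M$.

\begin{prop}
The group $E_M=\langle a_{13}^2,a_{14}^2,a_{23}^2,a_{24}^2\rangle\subset\br_4$ is not finitely presentable.
\end{prop}

\proof
Here $C_M$ is a product of two infinite dihedral groups. Its generators are pairwise non-conjugate, so $S\subset\pbr_4$. Projecting to the two factors shows that $S$ is defined by the vanishing of the linking numbers $\mathit{lk}_{12}$ and $\mathit{lk}_{34}$. Both are $1$ on the generator of the centre $Z$. By theorem \ref{stab}, $E_M$ is therefore isomorphic to the kernel of
$$
\mathit{lk}_{12}-\mathit{lk}_{34}:\ \pbr_4/Z\to\mathbb Z.
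$$
The group $\pbr_4/Z\cong F_3\rtimes F_2$ has cohomological dimension $2$ and Euler characteristic $2$. If $E_M$ were finitely presentable, its rational homology would be finite dimensional. The Wang sequence would then force this Euler characteristic to vanish.
\qed

Two problems remain. We have not determined a complete set of relations for $E_M$ when one of the conditions (1)--(6) fails, nor the matrices for which finitely many suffice. And we have not treated the exponent $1$, for which the stabiliser should be taken in the Artin group, cf.\ \cite{loe}.

\end{document}
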